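\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{times}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\Hk}{\mathbb{H}^3_{-\kappa}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\na}{\nabla}
\newcommand{\pl}{\partial}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{On $C^{1,1}$ Isometric Embeddings of Complete Surfaces into Hyperbolic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every complete simply connected surface with Gauss curvature $K\geq-\kappa$ has a convex $C^{1,1}$ isometric embedding into the hyperbolic space of curvature $-\kappa$, and that no other topological type has this property. The proof rests on an optimal interior estimate of the mean curvature. It shows that a convex surface with a $C^{3,1}$ intrinsic metric is $C^{1,1}$ away from the complete geodesics it contains. We also embed every complete surface with $K\geq-\kappa$, except the projective plane, into a hyperbolic 3-manifold with $C^{1,1}$ regularity.
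\end{abstract}

\section{Introduction}

The Weyl problem in the hyperbolic space $\Hk$ of curvature $-\kappa<0$ was solved by Pogorelov:
\begin{thm*}[\cite{Po}]
Every smooth metric on $S^2$ with Gauss curvature $K>-\kappa$ is induced by a smooth convex embedding into $\Hk$.
\end{thm*}

The problem degenerates where $K$ equals the ambient curvature. In $\R^3$, Guan-Li \cite{GL} and Hong-Zuily \cite{HZ} obtained $C^{1,1}$ embeddings of spheres with $K\geq0$, and Hong \cite{Ho} treated complete noncompact surfaces. Jiang and Shi \cite{JS} recently showed that a $C^2$ embedding of such a sphere need not exist. In hyperbolic space, Chang and Xiao \cite{CX} allowed finitely many degenerate points. Lin and Wang removed this restriction (see also Guan-Lu \cite{GLu}):
\begin{thm*}[\cite{LW}, Theorem A]
Every smooth metric on $S^2$ with $K\geq-\kappa$ is induced by a $C^{1,1}$ embedding into $\Hk$.
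\end{thm*}

What remains true without compactness? We first fix some terms. A \emph{convex body} is a closed convex set $\Omega\subsetneq\Hk$ with interior points, possibly unbounded. Its \emph{ideal boundary} $\Lambda(\Omega)$ is the set of its limit points on the sphere at infinity. A \emph{convex embedding} is a homeomorphism onto the boundary of a convex body; it is automatically proper. Surfaces are connected, and \emph{planar} means homeomorphic to a domain in $S^2$. The classes $C^{k,1}$ are understood locally. Alexandrov constructed generalized solutions:
\begin{thm*}[\cite{Al48}; see also \cite{LLR}]
A complete planar surface of curvature at least $-\kappa$ is isometric to the boundary of a convex body in $\Hk$, or to a doubly covered convex subset of a plane.
\end{thm*}

These solutions need not be $C^1$. A plane folded along a geodesic is a convex surface with a real analytic metric. Our main result says that, for simply connected surfaces, singularities can always be avoided.

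\begin{thmA}
Let $(S,\sigma)$ be a complete simply connected surface with a $C^{3,1}$ metric and $K\geq-\kappa$. Then $(S,\sigma)$ has a convex $C^{1,1}$ isometric embedding into $\Hk$. It can be chosen so that the ideal boundary of the convex body is empty, a point or a closed round disc.
\end{thmA}

No bound on the geometry at infinity is assumed, and the set $\{K=-\kappa\}$ is arbitrary.

The proof has two parts. The first is a regularity theorem for arbitrary convex surfaces, which locates their singularities. The second is the construction of a convex surface that avoids those locations. We state the first part with $\kappa=1$, writing $\HH=\mathbb H^3_{-1}$ and $H$ for the sum of the principal curvatures.

\begin{thmB}
Let $\Omega\subset\HH$ be a convex body such that the intrinsic metric of $\Sigma=\pl\Omega$ is a $C^{3,1}$ Riemannian metric.
\begin{itemize}
\item[(i)] $\Sigma$ is $C^{1,1}$ outside the convex hull of $\Lambda(\Omega)$. Each point near which $\Sigma$ is not $C^{1,1}$ lies on a complete geodesic of $\HH$ contained in $\Sigma$. Along any such geodesic, $K=-1$.
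\item[(ii)] Let $d$ be the distance to a nonempty closed convex set $A$ whose closure contains $\Lambda(\Omega)$. Put $M=\sup_\Sigma(K+1)+\sup_\Sigma|\na^2K|$. Then, almost everywhere on $\Sigma\setminus A$,
\[
H\sinh d\leq128\,(1+\sqrt M)\cosh\Big(\sup_\Sigma d\Big).
\]
\end{itemize}
\end{thmB}

The factors $\sinh d$ and $\cosh(\sup d)$ are both of optimal order (Remark \ref{sharp}). The estimate is an improvement even for closed surfaces. If $\Sigma$ lies in a ball of radius $R$, it gives
\begin{equation}\label{closed}
\max_\Sigma H\leq C(1+\sqrt M)\cosh R
\end{equation}
with an absolute constant $C$. The bounds obtained in \cite{LW,GLu} grow doubly exponentially in $R$. The estimate of Schlenker \cite{Sc} for unbounded surfaces requires $K\geq-1+\epsilon$. Our test function, a principal curvature times a function of the height of a cap, follows Pogorelov's interior estimate \cite{Po}, and we start from the same differential identity as \cite{LW}. The new ingredient is a cubic correction of the height. It replaces both the lower bound on $K+1$ and the exponential weight.

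Convex surfaces with round ideal boundary have been studied intensively since Luo and Wu \cite{LuWu} related them to Koebe's circle domain conjecture. For existence we refer to Zhao \cite{Z2}, who also obtains smooth realizations in the nondegenerate case. For rigidity we refer to Luo-Luo-Rao \cite{LLR} and Zhao \cite{Z1}. What we claim in Theorem A is the regularity in the degenerate case, and not the existence or uniqueness of a generalized solution. For completeness we include the construction that we need. It uses conformal approximation as in \cite{Sc} and the length-area method as in \cite{LuWu}.

Our last theorem treats all other topological types.

\begin{thmC}
Let $(S,\sigma)$ be a complete surface with a $C^{3,1}$ metric and $K\geq-\kappa$.
\begin{itemize}
\item[(i)] Unless $S$ is the projective plane, $(S,\sigma)$ has a $C^{1,1}$ isometric embedding onto the boundary of a locally convex domain in a complete 3-manifold of constant curvature $-\kappa$.
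\item[(ii)] If $S$ is planar and $\{K=-\kappa\}$ contains no complete geodesic, then $(S,\sigma)$ has a convex $C^{1,1}$ isometric embedding into $\Hk$.
\end{itemize}
On the other hand:
\begin{itemize}
\item[(iii)] Every surface that is not simply connected carries a complete smooth metric with $K\geq-\kappa$ that has no convex $C^{1,1}$ isometric embedding into $\Hk$.
\end{itemize}
\end{thmC}

The exception in (i) is necessary, since an embedded projective plane would lift to $\Hk$. For closed surfaces of higher genus with $K>-\kappa$, (i) goes back to Gromov \cite{Gr}. Generalized solutions for closed surfaces are treated in \cite{FIV,Pr}. Part (iii) concerns convex embeddings only; we do not study nonconvex ones.

Section 2 collects the formulae and the classical theorems that we use. The a priori estimate is derived in section 3. In section 4 we transfer it to general convex surfaces and prove Theorem B. Theorems A and C are proved in sections 5 and 6. By scaling, we take $\kappa=1$ from now on.

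\section{The linear functions and convex bodies in hyperbolic space}

We view $\HH$ as the hyperboloid in $\R^{3,1}$. Let $X$ be a convex $C^{1,1}$ isometric embedding of $(S,\sigma)$, with outward normal $\nu$ and second fundamental form $h\geq0$. Almost everywhere,
\begin{equation}\label{gauss}
\na^2X=X\sigma-\nu h,\qquad \det h=K+1 .
\end{equation}
The signed distance $t$ to a plane satisfies $\sinh t=\langle a,X\rangle$ for a unit spacelike vector $a$. Write $\ell=\sinh t$ and $\ell^\perp=\langle a,\nu\rangle$. Then
\begin{equation}\label{linear}
\na^2\ell=\ell\sigma-\ell^\perp h,\qquad|\na\ell|^2+(\ell^\perp)^2=\cosh^2t .
\end{equation}

Convex hulls and limits of convex bodies are taken in the closed Klein ball, where convexity is Euclidean convexity. Conformal arguments take place in the Poincar\'e ball. Let $\sigma_0$ be the round metric on $S^2$, with gradient $\na_0$ and Laplacian $\Delta_0$. Besides the theorems of Pogorelov and Alexandrov quoted above, we use the following facts.

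\begin{itemize}
\item[(F1)] \emph{Rigidity} (Pogorelov \cite{Po}, Milka \cite{Mi}). An intrinsic isometry between the boundaries of two compact convex bodies extends to an isometry of $\HH$.

\item[(F2)] \emph{Convergence of convex surfaces} (Alexandrov \cite{Al48}). Suppose compact convex bodies $\Omega_j$ converge to a convex body $\Omega$, and $x_j,y_j\in\pl\Omega_j$ converge to $x,y\in\HH$. Then the intrinsic distance from $x_j$ to $y_j$ converges to the one from $x$ to $y$. (The case of unbounded $\Omega$ follows from the compact case by intersecting with large balls. Different components of $\pl\Omega$ are at infinite distance.)

\item[(F3)] \emph{Isothermal coordinates} (Reshetnyak, Huber; see \cite{Re,Tr}). The boundary of a compact convex body is isometric to $(S^2,e^{2u}\sigma_0)$, where $u,e^{2u}\in L^1$, and $1+e^{2u}-\Delta_0u$ is a nonnegative measure whose atoms have mass less than $2\pi$. Local isometries between such metrics are conformal or anticonformal.

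\item[(F4)] \emph{Convergence of conformal metrics} (Reshetnyak; see \cite{Re,Tr}). Let $u_j\to u$ in $L^1(S^2)$ and $1-\Delta_0u_j=\omega_j^+-\omega_j^-$, where the nonnegative measures $\omega_j^\pm$ converge weakly to $\omega^\pm$. If the atoms of $\omega^+$ have mass less than $2\pi$, then the distance functions of $e^{2u_j}\sigma_0$ converge uniformly to that of $e^{2u}\sigma_0$.

\item[(F5)] \emph{Area bound} (Luo-Wu \cite{LuWu}). In the Poincar\'e ball, the boundary of a convex body has Euclidean area at most $16\pi$.
\end{itemize}

Center the Poincar\'e ball at an interior point of a convex body $\Omega$. Radial projection is then a Lipschitz homeomorphism from $\pl\Omega$ onto $S^2\setminus\Lambda(\Omega)$.

\begin{lem}\label{cover}
Fix a nonempty open set $V\subset\pl\Omega$. There is a constant $C$ with the following property. If a compact subsurface of $\pl\Omega$ contains $V$ and is bounded by $N$ Jordan curves of Euclidean length at most $\epsilon$, then $\Lambda(\Omega)$ is covered by $N$ sets of diameter at most $C\epsilon$.
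\end{lem}
\begin{proof}
We may assume that $\epsilon$ is small. Each projected curve bounds a disc of diameter $O(\epsilon)$. This disc cannot contain the projection of $V$. So the projected subsurface is the complement of these $N$ discs, and it misses $\Lambda(\Omega)$.
\end{proof}

\begin{lem}\label{interior}
Let $\Omega_j$ be smooth compact convex bodies converging to a convex set $\Omega$. Suppose that there are $\delta>0$ and sets $V_j\subset\pl\Omega_j$, lying in a fixed ball of $\HH$, such that $V_j$ has area at least $\delta$ and $K+1\geq\delta$ on $V_j$. Then $\Omega$ has interior points.
\end{lem}
\begin{proof}
We work in the Klein model. On a fixed ball the hyperbolic and Euclidean fundamental forms are comparable. Hence the Euclidean area and Gauss curvature of $V_j$ are also bounded below.

Suppose that $\Omega$ lies in a plane, and let $Z$ be its boundary in that plane. The $\epsilon$-neighborhood of $Z$ is covered by $O(1/\epsilon)$ balls of radius $2\epsilon$. A convex surface has area at most $16\pi\epsilon^2$ in each of them. So for a small fixed $\epsilon$, the part of $V_j$ outside this neighborhood has area bounded below, and so does its Gauss image. But the normals on this part converge uniformly to the two normals of the plane. This is a contradiction.
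\end{proof}

\section{The mean curvature estimate}

\begin{prop}\label{estimate}
Let $\Sigma\subset\HH$ be a smooth closed convex surface and $t$ the signed distance to a plane. Put $D=\Sigma\cap\{t>0\}$, $T=\max_\Sigma t$ and $M=\sup_D(K+1)+\sup_D|\na^2K|$. Then
\begin{equation}\label{cap}
H\sinh t\leq128\,(1+\sqrt M)\cosh T\qquad\text{on }D.
\end{equation}
\end{prop}
\begin{proof}
Let $\lambda\geq\mu\geq0$ be the principal curvatures. Set
\[
E=K+1=\lambda\mu,\qquad F=\cosh T,\qquad\phi=\ell+\frac{\ell^3}{F^2}.
\]
With primes denoting derivatives in $\ell$, we have on $D$
\begin{equation}\label{phi}
\ell\leq\phi\leq2\ell,\qquad1\leq\phi'\leq4,\qquad\phi''\geq0,\qquad\ell\phi'-\phi=\frac{2\ell^3}{F^2}.
\end{equation}
The function $\lambda\phi$ vanishes on $\pl D$, so it attains its maximum at some $p\in D$. As $H\ell\leq2\lambda\phi$, it suffices to show that
\begin{equation}\label{goal}
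\lambda\ell\leq(32+\sqrt{2M})F\qquad\text{at }p .
\end{equation}
This is clear if $\lambda\leq2\mu$, since then $\lambda^2\leq2E$. It is also clear if $\lambda\ell\leq32\cosh t$. We therefore assume that, at $p$,
\begin{equation}\label{large}
\lambda>2\mu,\qquad\lambda\ell>32\cosh t .
\end{equation}
In particular $\lambda$ is smooth near $p$.

We compute at $p$ in principal directions $e_1,e_2$, and put $Lv=\mu v_{;11}+\lambda v_{;22}$. The second derivatives of a simple eigenvalue satisfy
\[
\lambda_{;aa}=h_{11;aa}+\frac{2(h_{12;a})^2}{\lambda-\mu}\geq h_{11;aa}.
\]
The Codazzi equation gives $h_{12;1}=\lambda_2$ and $h_{11;22}=h_{22;11}+K(\lambda-\mu)$. Differentiating $\det h=K+1$, we get
\[
K_1=\mu\lambda_1+\lambda\mu_1,\qquad K_{;11}=\mu h_{11;11}+\lambda h_{22;11}+2\lambda_1\mu_1-2\lambda_2^2 .
\]
Therefore $L\lambda\geq K_{;11}-2\lambda_1\mu_1+2\lambda_2^2+K\lambda(\lambda-\mu)$. After eliminating $\mu_1$ this reads
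\begin{equation}\label{Llambda}
L\lambda-\frac2\lambda\left(\mu\lambda_1^2+\lambda\lambda_2^2\right)\geq K_{;11}-\frac{2K_1\lambda_1}{\lambda}+K\lambda(\lambda-\mu).
\end{equation}
At $p$ we have $\na\lambda/\lambda=-\na\phi/\phi$ and $L(\lambda\phi)\leq0$. The latter says that $\lambda L\phi$ plus $\phi$ times the left side of \eqref{Llambda} is nonpositive. Hence
\begin{equation}\label{max}
L\phi+K(\lambda-\mu)\phi\leq-\frac1\lambda\left(K_{;11}\phi+2K_1\phi_1\right).
\end{equation}

Consider the left side. By \eqref{linear} and \eqref{phi},
\[
L\phi\geq\phi'\,(H\ell-2E\ell^\perp)\geq\lambda\ell\phi'-8E\cosh t .
\]
Since $K=E-1$ and $\lambda>2\mu$, we also have $K(\lambda-\mu)\phi\geq\frac12E\lambda\ell-\lambda\phi$.

For the right side we need a bound on $\na K$. By \eqref{large}, $1/\lambda<t(p)$, so geodesics of length $1/\lambda$ from $p$ stay in $D$. Apply Taylor's formula to $E\geq0$ along such a geodesic in the direction of $-\na K$. This gives
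\[
|\na K|\leq\lambda E+\frac{M}{2\lambda}.
\]
Moreover $|\na\phi|\leq4\cosh t$. Inserting these bounds into \eqref{max}, we obtain
\[
\frac{2\lambda\ell^3}{F^2}+E\left(\frac{\lambda\ell}2-16\cosh t\right)\leq\frac{2M\ell}{\lambda}+\frac{4M\cosh t}{\lambda^2}.
\]
By \eqref{large}, the bracket is positive and the right side is at most $3M\ell/\lambda$. Thus $(\lambda\ell)^2\leq2MF^2$, and \eqref{goal} follows.
\end{proof}

\section{The regularity of convex surfaces}

To apply Proposition \ref{estimate} to a general convex surface, we need smooth approximations whose curvature is controlled in $C^2$ wherever the given metric is regular. We smooth the metric first, and then recover the surface by rigidity.

\subsection{Smoothing of the metric}

The curvature of $W^{-1}\sigma_0$ is given by
\begin{equation}\label{KW}
2K=2W+\Delta_0W-\frac{|\na_0W|^2}{W}.
\end{equation}
The right side is concave in $W$. So it is the inverse of the conformal factor that should be mollified.

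Let $\eta_j$ be smooth conjugation-invariant probability densities on $SO(3)$ whose supports shrink to the identity. Put
\[
W*\eta_j(x)=\int_{SO(3)}W(gx)\,\eta_j(g)\,dg .
\]
This function is smooth for integrable $W$. The operation commutes with $\Delta_0$ and with reflections.

\begin{lem}\label{smoothing}
Let $u:S^2\to(-\infty,\infty]$ be finite almost everywhere. Suppose that for each $m\in\R$ the function $v=\min(u,m)$ is integrable and satisfies
\begin{equation}\label{super}
\Delta_0v\leq1+e^{2v}
\end{equation}
in the sense of distributions. Put $W=e^{-2u}$, $W_j=W*\eta_j$ and $\sigma_j=(1+\frac1j)W_j^{-1}\sigma_0$.
\begin{itemize}
\item[(a)] $W$ is bounded, and $\sigma_j$ is a smooth metric with curvature $K_j>-1$.
\item[(b)] Suppose that, on an open set $U$, the metric $\sigma=e^{2u}\sigma_0$ is $C^3$ and its curvature $K$ is $C^{1,1}$. Then on each compact $U'\subset U$ we have $\sigma_j\to\sigma$ in $C^3$, and
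\[
\limsup_{j}\,\sup_{U'}|\na^2K_j|\leq\sup_U|\na^2K|.
\]
\end{itemize}
\end{lem}
\begin{proof}
The Laplacian of $v$ is bounded above, so $v$ is bounded below. Thus $W$ is bounded. Being bounded with Laplacian bounded above, $v$ belongs to $H^1$. Let $w=e^{-2v}$, and test \eqref{super} with $w$ times a nonnegative smooth function. This gives
\[
\Delta_0w+2w+2\geq\frac{|\na_0w|^2}{w}
\]
in the sense of distributions. By the Cauchy-Schwarz inequality, $w*\eta_j$ satisfies the same inequality. As $m\to\infty$, $w\to W$ uniformly, so $w*\eta_j\to W_j$ in $C^\infty$. Also $W_j>0$, because $W>0$ almost everywhere. By \eqref{KW}, the curvature of $W_j^{-1}\sigma_0$ is at least $-1$. This proves (a).

In (b), $W_j\to W$ in $C^3$ on compact subsets of $U$. Write $G(W)=|\na_0W|^2/W$. On $U'$, for large $j$, \eqref{KW} gives
\[
\Big(1+\frac1j\Big)K_j=K*\eta_j+\frac12\big(G(W)*\eta_j-G(W_j)\big).
\]
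Both $G(W)*\eta_j$ and $G(W_j)$ tend to $G(W)$ in $C^2$. The term $K*\eta_j$ is an average of functions $K\circ g$, with $g$ tending to the identity. The assertion follows.
\end{proof}

A $C^{3,1}$ metric has a $C^{3,\alpha}$ conformal factor in isothermal coordinates, and its curvature is $C^{1,1}$. So (b) applies to it.

\subsection{Approximation of the surface}

\begin{prop}\label{approx}
Let $Q$ be a compact convex body, and let $U\subset\pl Q$ be an open set on which the intrinsic metric is $C^{3,1}$. Suppose that $K>-1$ at some point of $U$. Then there are smooth convex embeddings $X_j:S^2\to\HH$ converging uniformly to a homeomorphism $X:S^2\to\pl Q$, whose induced metrics converge on every open subset of $X^{-1}(U)$ as in Lemma \ref{smoothing}(b).
\end{prop}
\begin{proof}
Let $X:(S^2,e^{2u}\sigma_0)\to\pl Q$ be the isometry given by (F3). On $X^{-1}(U)$ it provides isothermal coordinates for the $C^{3,1}$ metric. Kato's inequality turns $\Delta_0u\leq1+e^{2u}$ into \eqref{super}. Let $W_j=e^{-2u_j}$ and $\sigma_j$ be as in Lemma \ref{smoothing}.

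Along a subsequence, $W_j\to W$ almost everywhere. By Jensen's inequality $e^{2u_j}\leq e^{2u}*\eta_j$, and the right side converges in $L^1$. Hence $e^{2u_j}\to e^{2u}$ in $L^1$. The $u_j$ are uniformly bounded below, so also $u_j\to u$ in $L^1$. We may now apply (F4) with
\[
\omega_j^+=1+e^{2u_j}-\Delta_0u_j,\qquad\omega_j^-=e^{2u_j}.
\]
It shows that the distance functions of $\sigma_j$ converge uniformly to that of $\pl Q$.

Pogorelov's theorem gives smooth convex isometric embeddings $X_j$ of $\sigma_j$. Normalize them to agree at one point. They are equicontinuous, so a subsequence converges uniformly to a map $X'$, and the enclosed bodies converge to a compact convex set $Q'$. Since $K>-1$ somewhere in $U$, Lemma \ref{interior} shows that $Q'$ has interior points. By (F2), $X'$ is an isometry from $(S^2,e^{2u}\sigma_0)$ onto $\pl Q'$. By (F1), $X'$ and $X$ differ by an isometry of $\HH$. We compose all the $X_j$ with this isometry.
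\end{proof}

We obtain a local form of Theorem B.

\begin{prop}\label{local}
Let $\Omega$ be a convex body and $t$ the signed distance to a plane. Suppose that $\Omega\cap\{t\geq0\}$ is compact, and that the intrinsic metric is $C^{3,1}$ on a neighborhood $U$ of $\pl\Omega\cap\{t\geq0\}$ in $\pl\Omega$. Then $D=\pl\Omega\cap\{t>0\}$ is a $C^{1,1}$ isometrically embedded surface. Moreover \eqref{cap} holds almost everywhere on $D$, with the suprema in $M$ taken over $U$.
\end{prop}
\begin{proof}
We may assume that $D$ is nonempty. If $\Omega\subset\{t\geq0\}$, let $Q=\Omega$. By the Gauss-Bonnet theorem, $K>0$ somewhere on $\pl Q$. Otherwise, choose a smooth strictly convex body $B$ that contains $\Omega\cap\{t\geq0\}$ in its interior and omits some interior point of $\Omega$. Let $Q=\Omega\cap B$. Then $\pl Q$ contains an open piece of $\pl B$, on which the metric is smooth and $K>-1$.

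In both cases $\pl Q$ agrees with $\pl\Omega$ near $\{t\geq0\}$, and Proposition \ref{approx} applies. For large $j$, the sets $\{t\circ X_j\geq0\}$ lie in a fixed compact subset of $X^{-1}(U)$. Proposition \ref{estimate} therefore applies to $X_j$, with constants satisfying $\limsup M_j\leq M$ and $T_j\to T$. By \eqref{gauss}, the $X_j$ are bounded in $C^2$ on compact subsets of $X^{-1}(D)$. So they converge in $C^1$ there, and $X$ is $C^{1,1}$ and isometric. The second fundamental forms converge weakly, and \eqref{cap} passes to the limit.
\end{proof}

\subsection{The singular set}

\begin{proof}[Proof of Theorem B]
Write $\Lambda=\Lambda(\Omega)$. Let $x\in\Sigma$ lie outside $\conv\Lambda$. There is a plane with $t(x)>0$ such that the closure of $\{t\geq0\}$ misses $\Lambda$. Then $\Omega\cap\{t\geq0\}$ is compact, and $\Sigma$ is $C^{1,1}$ near $x$ by Proposition \ref{local}.

Now let $x\in\Sigma\cap\conv\Lambda$. By Carath\'eodory's theorem, $x$ is in the relative interior of a simplex with vertices in $\Lambda$. This ideal simplex lies in a supporting plane at $x$, and hence in $\Sigma$. If it is a triangle, then $\Sigma$ is totally geodesic near $x$. Otherwise it is a complete geodesic through $x$.

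Next suppose that $K(x)>-1$. Apply Proposition \ref{approx} to the intersection of $\Omega$ with a ball centered at $x$. In the Klein model, the approximating surfaces are, near $x$, graphs of convex functions $\psi_j$ over a fixed disc, with $\det D^2\psi_j\geq c>0$. Their limit satisfies the same inequality in the sense of Alexandrov. In two dimensions this forces strict convexity \cite{Al42}. So no geodesic of $\HH$ contained in $\Sigma$ passes through $x$. This proves (i).

For (ii), let $x\in\Sigma\setminus A$ and let $y$ be the nearest point of $A$. Take the plane perpendicular to the segment $[y,x]$ at a small distance $\epsilon$ from $y$, oriented so that $t(x)=d(x)-\epsilon$. The closure of $\{t\geq0\}$ misses the closure of $A$. Hence $\Omega\cap\{t\geq0\}$ is compact, and $t\leq d$ on it. Near $x$ we have $t\geq d-2\epsilon$. Apply Proposition \ref{local} and let $\epsilon\to0$.
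\end{proof}

To obtain \eqref{closed} at a point $x$, let $A$ be the point at distance $1$ from the center of the ball, on the side opposite to $x$. Then $d(x)\geq1$ and $\sup d\leq R+1$.

\begin{rem}\label{sharp}
Each part of Theorem B is sharp.

(a) The folded plane shows that complete geodesics can be singular.

(b) The tube of radius $r$ about a geodesic $A$ is flat, so $M=1$. It has $d=r$ and $H=\coth r+\tanh r$. Thus equality holds in (ii) up to an absolute constant, for every $r>0$.

(c) Take the convex hull of two unit balls with centers at distance $2L$. Its boundary consists of two spherical caps and a neck on which $K=-1$. As $L\to\infty$, the pieces near each of the two joining circles converge smoothly. So the surface can be rounded near these circles with $M$ bounded independently of $L$. The waist has radius $\rho$ with $\sinh\rho=\sinh1/\cosh L$, and there $H\geq\coth\rho$. The surface lies in a ball of radius $L+O(1)$. Hence the factor $\cosh R$ in \eqref{closed}, and with it the factor $\cosh(\sup d)$ in (ii), is of optimal order.
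\end{rem}

\section{Isometric embeddings into $\HH$}

We now prove Theorem A. If $K\equiv-1$, then $S$ embeds as a plane, which bounds a half-space. So we assume that $K\not\equiv-1$.

By Theorem B it suffices to realize $(S,\sigma)$ as the boundary of a convex body $\Omega$ for which $\Lambda(\Omega)$ is empty, a point or a closed round disc. Indeed, in the first two cases $\conv\Lambda(\Omega)$ does not meet $\HH$. In the third case it is a half-space contained in $\Omega$. If $\pl\Omega$ met this half-space, its boundary plane would support $\Omega$. Then $\Omega$ would equal the half-space, and $K\equiv-1$.

We distinguish the conformal types of $S$.

\subsection{The sphere and the plane}

A doubly covered planar set has $K=-1$ on a dense open subset, hence everywhere by continuity. So Alexandrov's theorem gives an isometry $X:S\to\pl\Omega$ for some convex body $\Omega$. If $S$ is compact, then $\Lambda(\Omega)$ is empty.

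Suppose that $S$ is conformal to $\mathbb C$. As a map into the Poincar\'e ball, $X$ is locally Lipschitz and conformal almost everywhere. By (F5) its Euclidean Dirichlet integral is at most $32\pi$. By the Courant-Lebesgue lemma, there are radii $s_k\to\infty$ such that the Euclidean length of $X(\{|z|=s_k\})$ tends to zero. Lemma \ref{cover} shows that $\Lambda(\Omega)$ is a single point.

\subsection{The disc}

Here an arbitrary generalized solution may be singular. We construct one as a limit of symmetric closed surfaces.

\medskip\noindent\emph{Step 1: the approximating surfaces.}
Identify $S$ conformally with the open upper hemisphere, with pole $x_0$, and write $\sigma=e^{2u}\sigma_0$. By Yau's Schwarz lemma \cite{Ya}, a complete conformal metric on the disc with $K\geq-1$ dominates the Poincar\'e metric. Hence $u\to\infty$ at the equator. Extend $u$ to $S^2$ by reflection, with $u=\infty$ on the equator.

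Off the equator, $K\geq-1$ means $\Delta_0u\leq1+e^{2u}$. Near the equator, $\min(u,m)$ is constant. So \eqref{super} holds. Lemma \ref{smoothing} gives smooth reflection-invariant metrics $\sigma_j$ on $S^2$ with $K_j>-1$, converging to $\sigma$ in $C^3$ on compact subsets of $S$.

Let $X_j:(S^2,\sigma_j)\to\pl\Omega_j$ be Pogorelov's embeddings, with $X_j(x_0)$ at the center of the ball. By (F1), the reflection of $S^2$ extends to a nontrivial isometry of $\HH$. It fixes the image of the equator, which is a Jordan curve. So it is the reflection in a plane $P_j$. The surface $\pl\Omega_j$ meets $P_j$ only in that curve, and therefore $X_j(S)$ lies on one side of $P_j$.

\medskip\noindent\emph{Step 2: the limit.}
Pass to a subsequence such that $X_j\to X$ locally uniformly on $S$, $\Omega_j\to\Omega_\infty$, and the closures of the $P_j$ converge to a set $P$. This set is either the closure of a plane or one ideal point. Since $K\not\equiv-1$, Lemma \ref{interior} shows that $\Omega_\infty$ is a convex body.

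Because $\sigma$ is complete, each ball $B_{\sigma_j}(x_0,r)$ lies in a fixed compact subset of $S$ for large $j$. Hence the distances of $\sigma_j$ converge on $S$ to those of $\sigma$. By (F2), $X$ preserves intrinsic distances. Let $\Sigma$ be the component of $\pl\Omega_\infty$ containing $X(x_0)$. Again by (F2), each point of $\Sigma$ is a limit of points $X_j(q_j)$, with $q_j$ at bounded distance from $x_0$. So $X$ is an isometry onto $\Sigma$. In particular, $X$ is proper.

The component $\Sigma$ by itself bounds a closed connected region $\Omega\supset\Omega_\infty$. This region is locally convex, and hence convex.

\medskip\noindent\emph{Step 3: the limit points of $\Sigma$ at infinity lie in $P$.}
We use Euclidean lengths in the Poincar\'e ball. Below, $\epsilon(\delta)$ denotes quantities that tend to zero with $\delta$ and do not depend on $\zeta$ or $j$.

Let $\zeta$ be a point of the equator and let $\delta>0$ be small. By (F5) and the Courant-Lebesgue lemma, there is a circle $\gamma_j$ about $\zeta$, of spherical radius between $\delta^2$ and $\delta$, such that $X_j(\gamma_j)$ has length at most $\epsilon(\delta)$. This circle meets the compact arc of the meridian in $S$ at distance between $\delta^2$ and $\delta$ from $\zeta$. On that arc $X_j\to X$ uniformly, and by properness $X$ is within $\epsilon(\delta)$ of the unit sphere. So for large $j$, the curve $X_j(\gamma_j)$ lies in an open half-space $\mathcal H_j$ of Euclidean diameter at most $\epsilon(\delta)$.

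By convexity, $\pl\Omega_j\setminus\mathcal H_j$ is connected. It contains $X_j(x_0)$ and misses $X_j(\gamma_j)$. Therefore $X_j$ maps the small disc bounded by $\gamma_j$ into $\mathcal H_j$. The image of this disc contains $X_j(\zeta)\in P_j$. Letting $j\to\infty$, we see that $X$ maps all points of $S$ within $\delta^2$ of the equator into the $\epsilon(\delta)$-neighborhood of $P$. This proves the claim.

\medskip\noindent\emph{Step 4: the ideal boundary.}
The set $S^2\setminus\Lambda(\Omega)$ is open and connected, and its boundary consists of the limit points of $\Sigma$. If $P$ is a point, then $\Lambda(\Omega)$ is that point.

Otherwise $P$ meets the sphere in a round circle. By Step 3, $\Lambda(\Omega)$ is either one of the two closed discs bounded by this circle, or a subset of the circle. Suppose that it is a subset of the circle. By Step 1, $\Sigma$ lies in a closed half-space bounded by $P$. Then so does $\Omega$, whose closure is $\conv(\Sigma\cup\Lambda(\Omega))$. This is impossible, since $\Omega_\infty\subset\Omega$ has interior points and is symmetric about $P$. So $\Lambda(\Omega)$ is a round disc, and Theorem A is proved. \qed

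\section{Isometric embeddings of surfaces with topology}

\subsection{Embeddings into hyperbolic 3-manifolds}

We need to know that the embeddings of Theorem A are rigid. For an ideal point this is known. For a round disc we give a short argument, in the manner of Ahlfors' proof of the Schwarz lemma; see \cite{Z1} for related rigidity theorems.

\begin{prop}\label{rigid}
Let $X_i:(S,\sigma)\to\pl\Omega_i$, $i=1,2$, be convex $C^{1,1}$ isometric embeddings. If the ideal boundaries are both points, or both round discs, then $X_1$ and $X_2$ differ by an isometry of $\HH$.
\end{prop}
\begin{proof}
By \cite{LLR}, an intrinsic isometry between the boundaries of two convex bodies extends to $\HH$ if their ideal boundaries have zero one-dimensional Hausdorff measure. This covers the case of points.

In the case of discs, $\Omega_i$ contains the half-space $\conv\Lambda(\Omega_i)$. Let $t_i\geq0$ be the distance of $X_i$ from this half-space, and let $n_i$ be the outward normal derivative of the signed distance to its boundary plane. The perpendicular from a point of $\pl\Omega_i$ to that plane continues into the interior of $\Omega_i$, so $n_i>0$. By \eqref{linear}, any signed distance $t$ with normal derivative $n$ satisfies
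\begin{equation}\label{darboux}
\na^2t=\tanh t\,(\sigma-dt^2)-nh,\qquad n^2=1-|\na t|^2 .
\end{equation}

Move the plane of $\Omega_2$ outward by $\epsilon$ along a fixed perpendicular. Let $t$ be the signed distance of $X_2$ from the new plane, and $n$ its normal derivative. The set $\{t\geq0\}\subset S$ is compact. So if $t>t_1$ somewhere, then $t-t_1$ has a positive maximum at a point $p$. There $\na t=\na t_1$ and $|n|=n_1$.

By Bony's maximum principle \cite{Bo}, there are points tending to $p$ at which \eqref{gauss} and \eqref{darboux} hold and along which $\limsup\na^2(t-t_1)\leq0$. Along a subsequence, the two second fundamental forms converge to forms $h_1,h_2\geq0$ at $p$ with equal determinants. They satisfy
\[
(\tanh t-\tanh t_1)(\sigma-dt_1^2)+n_1h_1\leq nh_2 .
\]
The first term is positive definite. Hence $n=n_1$ and $h_2>h_1$, which contradicts $\det h_1=\det h_2$.

Thus $t\leq t_1$. Letting $\epsilon\to0$ and exchanging the two embeddings, we get $t_1=t_2$. By \eqref{darboux} the second fundamental forms agree almost everywhere. The Lorentz transformation taking the frame $(X_1,dX_1,\nu_1)$ to $(X_2,dX_2,\nu_2)$ is then locally Lipschitz with zero derivative. So it is constant.
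\end{proof}

\begin{proof}[Proof of Theorem C(i)]
The sphere is covered by Theorem A. In the remaining cases the universal cover $\tilde S$ is contractible, and the deck group $\Gamma$ is torsion-free. Let $X:\tilde S\to\pl\Omega$ be given by Theorem A.

For $\gamma\in\Gamma$, apply Proposition \ref{rigid} to $X$ and $X\circ\gamma$. There is a unique isometry $\rho(\gamma)$ of $\HH$ that preserves $\Omega$ and satisfies $X\circ\gamma=\rho(\gamma)\circ X$. So $\rho$ is an injective homomorphism. Its image is discrete, because $X$ is a proper embedding and $\Gamma$ acts properly. A discrete torsion-free group acts freely on $\HH$. Hence $X$ descends to an embedding of $S$ onto the boundary of $\Omega/\rho(\Gamma)$ in the complete manifold $\HH/\rho(\Gamma)$.
\end{proof}

\subsection{Planar surfaces}

\begin{proof}[Proof of Theorem C(ii)]
The hypothesis implies $K\not\equiv-1$. As in section 5.1, Alexandrov's theorem realizes $(S,\sigma)$ as the boundary of a convex body. By Theorem B(i), a singular point would lie on a complete geodesic along which $K=-1$. There is no such geodesic.
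\end{proof}

\begin{proof}[Proof of Theorem C(iii)]
The boundary of a convex body is homeomorphic to an open subset of $S^2$. So if $S$ is not planar, any complete metric of constant curvature at least $-1$ will do. It remains to treat planar surfaces with at least two ends.

We first make an observation. Suppose that $\pl\Omega$ is $C^{1,1}$ and that $K=-1$ on an open subset $V$. By the area formula, the Gauss image of $V$ in the Klein model has measure zero. The Gauss image of a neighborhood of an exposed point has interior, so $V$ contains no exposed point. Since extreme points are limits of exposed points, $V$ contains no extreme point either. Therefore
\begin{equation}\label{hull}
\overline\Omega=\conv\big(\Lambda(\Omega)\cup\supp(K+1)\big).
\end{equation}

\medskip\noindent\emph{At least three ends.}
Decompose $S$ into pairs of pants, glued along a tree, with the isolated ends as punctures. Let $S_n$ be the union of the pants at distance at most $n$ from a fixed one. It has at most $3\cdot2^n$ boundary curves and punctures. Give $S$ a hyperbolic metric in which the punctures are cusps and the boundary curves of $S_n$ are geodesics of length $8^{-n}$. This metric is complete by the collar lemma.

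Suppose that $S$ is isometric to a $C^{1,1}$ surface $\pl\Omega$. Truncate the cusps of $S_n$ along horocycles of length $8^{-n}$. By Lemma \ref{cover}, $\Lambda(\Omega)$ is covered by $3\cdot2^n$ sets of diameter $O(8^{-n})$. In the Klein model, the union of all geodesics with both ends in $\Lambda(\Omega)$ is then covered by $O(4^n8^n)$ sets of diameter $O(8^{-n})$. So this union has zero area.

By \eqref{hull} and Carath\'eodory's theorem, every other point of $\pl\Omega$ is interior to an ideal triangle in $\pl\Omega$. Hence $h=0$ almost everywhere, and $\pl\Omega$ is a plane. This is a contradiction.

\medskip\noindent\emph{Two ends.}
Double a hyperbolic triangle with two ideal vertices and one right angle. The result is an annulus of area $\pi$, with two cusps and one cone point of angle $\pi$. Round off the cone point, as one rounds the tip of a convex circular cone in $\HH$. For each small $\epsilon$ this gives a complete smooth metric with $K\geq-1$ and area at least $3$, such that $\supp(K+1)$ has diameter at most $\epsilon$.

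Suppose that this annulus is isometric to a $C^{1,1}$ surface $\pl\Omega$. By Lemma \ref{cover}, applied with short horocycles, $\Lambda(\Omega)$ consists of two points. Let $\gamma\subset\Omega$ be the geodesic joining them. By \eqref{hull}, $\Omega$ lies in the convex hull of $\gamma$ and a closed ball $B$ of radius $\epsilon$.

If $B$ misses $\gamma$, then $\Omega$ lies in a wedge with edge $\gamma$ and angle less than $\pi$. So $\pl\Omega$ is not $C^1$, a contradiction.

If $B$ meets $\gamma$, then $\Omega$ lies in the convex hull $\Omega'$ of $\gamma$ and a ball of radius $2\epsilon$ centered on $\gamma$. The boundary of $\Omega'$ is a surface of revolution. Its radius is $O(\epsilon e^{-|s|})$, where $s$ is arclength on $\gamma$ from the center of the ball, and its area is $O(\epsilon)$. Since $\Lambda(\Omega')=\Lambda(\Omega)$, the nearest point projection maps $\pl\Omega'$ onto $\pl\Omega$. It does not increase area. So $\pl\Omega$ has area $O(\epsilon)$, which is false for small $\epsilon$.
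\end{proof}

\end{document}
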